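\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}

\title{On helicoids and Riemann examples for elliptic integrands in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every even elliptic integrand $F$ in $\R^3$ admits properly embedded helicoids with any prescribed limit normal. For each limit normal we also construct a two-parameter family of Riemann examples, that is, properly embedded periodic $F$-minimal surfaces of genus zero with infinitely many planar ends. No further symmetry of $F$ is assumed, and $F$ need not be close to the area integrand. Finally, we show that these helicoids are the only non-flat, simply connected, properly embedded periodic $F$-minimal surfaces with finite total curvature in the quotient.
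\end{abstract}

\maketitle

\section{Introduction}

An anisotropic surface energy assigns to a surface $\Sigma\subset\R^3$ with unit normal $N$ the integral $\int_\Sigma F(N)$. These energies model the interfaces of crystals, and the constant weight gives back the area. We refer to \cite{DR} for a recent account. We will work with the following class.

\begin{definition}
An \emph{even elliptic integrand} is a smooth function $F:\R^3\setminus\{0\}\to(0,\infty)$ such that $F(t\xi)=|t|F(\xi)$ for all $t\neq0$, and such that $A_\xi=D^2F(\xi)|_{\xi^\perp}$ is positive definite for all $\xi\in\s^2$. An immersed surface is \emph{$F$-minimal} if it is a critical point of $\int F(N)$ for compactly supported variations.
\end{definition}

For the area integrand, the properly embedded minimal surfaces of genus zero are the plane, the catenoid, the helicoid and the Riemann examples. Some of the steps towards this classification are the following:
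\begin{itemize}
\item L\'opez and Ros \cite{LR} and Collin \cite{Col} characterized the catenoid among the examples with finite topology and at least two ends.
\item Toubiana \cite{T} and Meeks and Rosenberg \cite{MR1} characterized the helicoid among periodic examples. Meeks and Rosenberg \cite{MR2} later removed the periodicity by means of the theory of Colding and Minicozzi \cite{CM}.
\item L\'opez, Ritor\'e and Wei \cite{LRW} characterized the Riemann examples by their quotient tori. Meeks, P\'erez and Ros \cite{MPR} proved that there are no other examples with infinitely many ends.
\end{itemize}

Part of the theory is available for a general integrand. This includes the Bernstein theorem of Jenkins \cite{J}, the compactness theorem of White \cite{W}, half-space theorems \cite{B,Y}, and min-max constructions with genus bounds \cite{DHW}. Much less is known about the model surfaces. If $F$ is rotationally symmetric, then there are rotational catenoids \cite{KP1}, and the usual helicoid with the same axis is $F$-minimal \cite{KuP}.

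This leaves the problem of deciding whether the two models with infinite total curvature, the helicoid and the Riemann examples, exist for an arbitrary integrand. We are not aware of a previous solution. The classical constructions use foliations by lines and circles, or reflections in lines and planes. In general none of these is available, since the only linear isometries preserving $F$ may be $\pm\mathrm{Id}$. Here we answer the question affirmatively for every even elliptic integrand. We begin with the helicoid.

\begin{theorem}\label{t:helicoid}
Let $F$ be an even elliptic integrand and let $e\in\s^2$. There is a non-flat, simply connected, properly embedded $F$-minimal surface $\mathcal H_e$ such that:
\begin{enumerate}
\item $\mathcal H_e$ is invariant under a translation parallel to $DF(e)$, and the quotient is an annulus with total curvature $-4\pi$.
\item $\mathcal H_e$ is transverse to every plane orthogonal to $e$. Its tangent planes tend to $e^\perp$ as the distance to the line $\R\,DF(e)$ tends to infinity.
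\end{enumerate}
\end{theorem}

In particular, no even elliptic integrand has interior curvature estimates for embedded $F$-minimal disks without further hypotheses. The curvature of $\epsilon\mathcal H_e$ blows up along the line $\R\,DF(e)$ as $\epsilon\to0$, and this line need not be orthogonal to the limit planes.

For the Riemann examples a period problem has to be solved. We write $P_h=\{x\in\R^3:\langle x,e\rangle=h\}$.

\begin{theorem}\label{t:riemann}
Let $F$ be an even elliptic integrand and let $e,v\in\s^2$ with $v\neq\pm e$. There is a connected, properly embedded $F$-minimal surface $\mathcal R_{e,v}$ of genus zero with infinitely many ends such that:
\begin{enumerate}
\item $\mathcal R_{e,v}$ is invariant under a translation $T$ with $\langle T,e\rangle=1$. The quotient is a twice punctured torus with total curvature $-8\pi$.
\item If $h\in\frac12\Z$, exactly one annular end is a graph asymptotic to $P_h$, and these are all the annular ends. If $h\notin\frac12\Z$, then $P_h$ cuts $\mathcal R_{e,v}$ transversally in a Jordan curve.
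\item The Gauss curvature vanishes at exactly one point of each $P_h$ with $h\in\frac12\Z$, and nowhere else. If the surface is oriented so that the end asymptotic to $P_h$ has limit normal $e$, then the normal at that point is $v$.
\end{enumerate}
\end{theorem}

By item (3), different values of $v$ give surfaces which do not differ by a translation and a dilation. Our last result extends the characterization of the periodic helicoid with finite total curvature in \cite{T,MR1}.

\begin{theorem}\label{t:unique}
Let $F$ be an even elliptic integrand, and let $\Sigma$ be a non-flat, simply connected, properly embedded $F$-minimal surface. Assume that $\Sigma$ is invariant under a non-zero translation and that the quotient has finite total curvature. Then $\Sigma$ is a translate of $t\,\mathcal H_e$ for some $e\in\s^2$ and $t\in\R\setminus\{0\}$.
\end{theorem}

We do not obtain the anisotropic analogue of the full classification. In particular, we prove no uniqueness statement for $\mathcal R_{e,v}$, and none for $\mathcal H_e$ without periodicity.

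The proofs use a Weierstrass representation in which the holomorphic one-form is replaced by a generalized analytic one in the sense of Bers and Vekua \cite{V}. The use of an adapted conformal structure and of quasiconformal methods for these surfaces is classical, see \cite{J,KP2}. For the Gauss maps that we prescribe, the representation has a two-dimensional space of solutions. The antipodal map acts on this space, and the desired surface is an eigenvector. Embeddedness is then obtained by deforming $F$ to the area integrand. Antipodally symmetric branch values, and the preservation of embeddedness along a deformation, were used by Meeks \cite{M} for triply periodic minimal surfaces, and we borrow both ideas from there.

Section 2 contains the representation formula, and Section 3 a criterion for embeddedness. The helicoids are constructed in Section 4 and the Riemann examples in Section 5. In Section 6 we prove Theorem \ref{t:unique}.

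\section{The representation formula}

Fix $F$ and $e$. Observe that $DF$ is odd, that $\langle DF(\xi),\xi\rangle=F(\xi)$, and that $A_\xi=A_{-\xi}$ is an endomorphism of $\xi^\perp$. Given an immersion $X$ with unit normal $N$, let $S$ be the symmetric endomorphism of $N^\perp$ with $S\circ dX=dN$. Then $X$ is $F$-minimal if and only if
\begin{equation}\label{e:minimal}
\tr(A_NS)=0 .
\end{equation}
This condition does not depend on the sign of $N$, and it implies that the Gauss curvature is non-positive. We will use two standard consequences.
\begin{enumerate}
\item The $F$-minimal graphs over a given plane solve a quasilinear elliptic equation in divergence form, which is the same for both orientations. Hence two of them that touch without crossing coincide near the contact point. Also, a $C^1$ graph which is $F$-minimal outside one point is a weak solution, so it is smooth.
\item The $\R^3$-valued form $DF(N)\times dX$ is closed. Indeed, its differential is $\tr(A_NS)N$ times the area form.
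\end{enumerate}

Consider on $\s^2$ the metric $\langle A_\xi\,\cdot,\cdot\rangle$, and choose a conformal diffeomorphism $\Phi:\Ch=\C\cup\{\infty\}\to\s^2$ for it with $\Phi(0)=e$ and $\Phi(\infty)=-e$. The antipodal map is an orientation reversing isometric involution without fixed points. It therefore reads as $z\mapsto-k/\bar z$ with $k>0$, and after rescaling $z$ we have
\[
\Phi\circ\sigma=-\Phi,\qquad \sigma(z)=-1/\bar z .
\]
We are still free to rotate the coordinate $z$.

Extend $\langle\,,\rangle$ bilinearly to $\C^3$, and let $W(z)\in\C^3$ be the gradient of the function $\Phi^{-1}$ at $\Phi(z)$ for the round metric. Equivalently,
\[
\langle W,\Phi\rangle=0,\qquad\langle W,\Phi_z\rangle=1,\qquad\langle W,\Phi_{\bar z}\rangle=0 .
\]
The map $c\mapsto\re(cW)$ is a real isomorphism from $\C$ onto $\Phi^\perp$. In the coordinate $1/z$ the role of $W$ is played by $-W/z^2$, so $|\re(cW)|$ is comparable to $|c|(1+|z|^2)$. Conformality means that $A_\Phi\Phi_z=\frac\lambda2\overline W$ for some function $\lambda>0$, whence
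\begin{equation}\label{e:conf}
A_\Phi\,d\Phi=\lambda\re(W\,d\bar z),\qquad
\langle A_\Phi^{-1}\re(cW),\re(cW)\rangle=|c|^2/\lambda .
\end{equation}
Since $\langle W_{\bar z},\Phi\rangle=-\langle W,\Phi_{\bar z}\rangle=0$, there are smooth functions $\alpha$ and $\beta$ on $\C$ such that
\begin{equation}\label{e:ab}
W_{\bar z}=-\alpha W-\bar\beta\,\overline W,\qquad |\alpha|+|\beta|\leq\frac{C}{1+|z|^2}.
\end{equation}
The bound follows by writing the same identity in the coordinate $1/z$.

The vector field $e-\langle e,\xi\rangle\xi$ on $\s^2$ vanishes only at $e$ and $-e$, where its differential is $-\mathrm{Id}$ and $\mathrm{Id}$, respectively. Consequently
\begin{equation}\label{e:mu}
\langle W,e\rangle=z\,\mu(z),
\end{equation}
where $\mu$ is continuous and has no zeros on $\Ch$, and $\mu(z)=-1+O(|z|)$ as $z\to0$.

\begin{proposition}\label{p:rep}
Let $M$ be a Riemann surface, $g:M\to\C$ a holomorphic function and $\omega$ a smooth $(1,0)$-form without zeros. Then $\eta=\re(W(g)\,\omega)$ is closed if and only if
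\begin{equation}\label{e:omega}
d\omega=\alpha(g)\,d\bar g\wedge\omega+\beta(g)\,dg\wedge\bar\omega .
\end{equation}
In that case the local primitives of $\eta$ are $F$-minimal immersions with unit normal $\Phi\circ g$.

Conversely, let $X$ be an $F$-minimal immersion with unit normal $N$. For a complex structure compatible with the metric $\langle A_N^{-1}dX,dX\rangle$, the map $g=\Phi^{-1}\circ N$ is meromorphic and $dX$ has the above form. Near the poles of $g$ the coordinate $1/z$ is used, so $\omega$ is globally a section of $K_M\otimes g^*K_{\Ch}$.
\end{proposition}

\begin{proof}
We have $dg\wedge\omega=0$. By \eqref{e:ab},
\[
d\eta=\re\Big(W(g)\big(d\omega-\alpha(g)\,d\bar g\wedge\omega-\beta(g)\,dg\wedge\bar\omega\big)\Big),
\]
which proves the first assertion. Identify $N^\perp$ with $\C$ by means of $c\mapsto\re(cW)$. By \eqref{e:conf}, the endomorphism $A_NS$ sends $\omega(w)$ to $\lambda\,\overline{dg(w)}$ for every tangent vector $w$. It is thus antilinear, and hence traceless.

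For the converse, define $\omega$ by $dX=\re(W(g)\,\omega)$, and take the complex structure for which $\omega$ has type $(1,0)$. By \eqref{e:conf} it is compatible with the stated metric. The endomorphism $A_NS$ is traceless and self-adjoint for $\langle A_N^{-1}\cdot,\cdot\rangle$, so it is antilinear. Therefore $dg$ is complex linear.
\end{proof}

The next lemma is a form of the Liouville theorem for generalized analytic functions \cite{V}. We include the short proof.

\begin{lemma}\label{l:liouville}
Let $a$ and $b$ be measurable functions on $\C$ with $|a|+|b|\leq C(1+|z|^2)^{-1}$. For each $c\in\C$ there is a unique $u_c\in W^{1,8}(\Ch)\subset C^{0,3/4}(\Ch)$ with
\[
(u_c)_{\bar z}=a\,u_c+b\,\overline{u_c},\qquad u_c(0)=c .
\]
If $c\neq0$, then $u_c$ has no zeros on $\Ch$. Every bounded $W^{1,8}_{\mathrm{loc}}$ solution on the complement of a finite set is one of the $u_c$. Moreover, $u_c$ is real linear in $c$, and it depends continuously on $a$ and $b$ for the norm $\sup(1+|z|^2)|\cdot|$.
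\end{lemma}

\begin{proof}
The forms $a\,d\bar z$ and $b\,d\bar z$ are bounded on $\Ch$. The operator $u\mapsto(\bar\partial u,u(0))$ is an isomorphism from $W^{1,8}(\Ch)$ onto $L^8(\Lambda^{0,1}\Ch)\oplus\C$. Given a bounded solution $u$ outside a finite set, choose $s\in W^{1,8}(\Ch)$ with $s_{\bar z}=a+b\bar u/u$, where the quotient is taken to be $0$ at the zeros of $u$. Then $u\exp(-s)$ is bounded and holomorphic outside a finite set, so it is constant. Thus $u\in W^{1,8}(\Ch)$, and $u$ is identically zero or has no zeros.

It follows that $u\mapsto(\bar\partial u-(au+b\bar u)d\bar z,\,u(0))$ is injective. As a compact perturbation of an isomorphism, it is an isomorphism. Its inverse depends continuously on $a$ and $b$.
\end{proof}

We will apply these results with $g=z$ and $\omega=u\,\varphi\,dz$ in two cases:
\begin{enumerate}
\item[(H)] $M=\C\setminus\{0\}$ and $\varphi=z^{-2}$.
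\item[(R)] $M$ is the torus $y^2=z(z-\rho)(z+1/\rho)$, where $\rho>0$, with the points over $0$ and $\infty$ removed, and $\varphi=1/(zy)$.
\end{enumerate}
In both cases $\varphi^2$ is a rational function of $z$. Hence $\bar\varphi/\varphi$ is a function of $z$ of modulus one, and for a function $u=u(z)$ equation \eqref{e:omega} becomes
\begin{equation}\label{e:u}
u_{\bar z}=\alpha\,u-\beta\,\frac{\bar\varphi}{\varphi}\,\bar u .
\end{equation}
Lemma \ref{l:liouville} provides solutions $u_c$, which are smooth away from the singular points of $\varphi$. We obtain a two-dimensional real vector space
\[
\mathcal V=\{\eta_c=\re(u_c\,W\varphi\,dz):\ c\in\C\}
\]
of closed forms on $M$. For $c\neq0$ their primitives are $F$-minimal immersions with unit normal $\Phi(z)$.

This remains true, in case (R), at the two points over $\rho$ and $-1/\rho$. There $\varphi\,dz$ is holomorphic and non-zero on $M$, and $u_cW$ is continuous. So the primitives are $C^1$ immersions, and their images are smooth by consequence (1) of \eqref{e:minimal}.

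In case (R) we denote by $\iota$ the involution $(z,y)\mapsto(z,-y)$, which satisfies $\iota^*\eta_c=-\eta_c$. The branch values are invariant under $\sigma$, so $\sigma$ has two lifts to $M$. Both commute with $\iota$.

\begin{lemma}\label{l:sigma}
The space $\mathcal V$ is invariant under pull-back by $\sigma$ in case (H), and by either lift of $\sigma$ in case (R).
\end{lemma}

\begin{proof}
Let $c\neq0$ and denote the pull-back of $\eta_c$ by $\eta'$. Its primitives are $F$-minimal and have unit normal $-\Phi$. Since $F$ is even, we may use $\Phi$ as their normal instead. Away from the branch points, Proposition \ref{p:rep} gives $\eta'=\re(u'W\varphi\,dz)$, where $u'$ solves \eqref{e:u}. In case (R), $u'$ depends only on $z$, because $\iota^*\eta'=-\eta'$.

For the round metric of $\Ch$, the norm of $\re(uW\varphi\,dz)$ is comparable to $|u|\,|\varphi|(1+|z|^2)^2$. The weight $|\varphi|(1+|z|^2)^2$ is a constant times a product of powers of the chordal distances to the singular points of $\varphi$. The exponents are $-2$ at $0,\infty$ in case (H). In case (R) they are $-\frac32$ at $0,\infty$ and $-\frac12$ at $\rho,-1/\rho$. So the weight is invariant under the isometry $\sigma$. Hence $u'$ is bounded, and $\eta'\in\mathcal V$ by Lemma \ref{l:liouville}.
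\end{proof}

\section{A criterion for embeddedness}

Consider the even elliptic integrands
\[
F_t(\xi)=(1-t)|\xi|+tF(\xi),\qquad t\in[0,1].
\]
The uniformizing map of a smooth metric on the sphere, normalized at three points, depends continuously on the metric in the $C^\infty$ topology \cite{AB,ES}. We can therefore choose maps $\Phi_t$ for $(F_t,e)$ as in Section 2, continuous in $t$ and with $\Phi_1=\Phi$.

We keep $M$ and $\varphi$ fixed. By Lemma \ref{l:liouville}, the corresponding functions $u_c^t$ are continuous in $(t,c)$ with values in $C^{0,3/4}(\Ch)$. Hence the forms $\eta^t_c$ are continuous in $(t,c)$, locally uniformly on $M$, and the asymptotic estimates of the next two sections are uniform in $t$.

For $t=0$, the map $\Phi_0$ is an inverse stereographic projection. In a suitable orthonormal basis with third vector $e$, we have
\begin{equation}\label{e:classical}
W=\tfrac12\big(1-z^2,\ i(1+z^2),\ -2z\big).
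\end{equation}
Then $\alpha=\beta=0$ and $u_c\equiv c$, so we recover the classical Weierstrass representation.

The ends will be controlled by the following observation.

\begin{lemma}\label{l:end}
Let $L:\C\to e^\perp$ be a real isomorphism, and let $Y:\{|w|\geq1\}\to e^\perp$ be a $C^1$ map with $|dY-L|\leq C|w|^{-3/4}$. Then $Y(w)=Lw+O(|w|^{1/4})$. If $r$ is large in terms of $C$ and $|L^{-1}|$, then $Y$ restricts to an embedding of $\{|w|\geq r\}$ whose image contains the complement of a disk.
\end{lemma}

\begin{proof}
The first assertion follows by integration. Two points $w,w'$ of $\{|w|\geq r\}$ can be joined in this set by a path of length at most $\frac\pi2|w-w'|$. Thus
\[
|Y(w)-Y(w')-L(w-w')|\leq\tfrac\pi2Cr^{-3/4}|w-w'|,
\]
which gives injectivity for large $r$. The image of the open set $\{|w|>r\}$ is open, unbounded, and closed in the complement of the compact set $Y(\{|w|=r\})$. This gives the last assertion.
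\end{proof}

Given $T\in\R^3$ with $\langle T,e\rangle\neq0$, we denote by $\Pi_T:\R^3\to e^\perp$ the linear projection along $T$.

\begin{proposition}\label{p:embedded}
Let $M$ be a connected non-compact surface, and let $\widetilde M\to M$ be a connected infinite cyclic covering with generator $\tau$. Let $X_t:\widetilde M\to\R^3$, $t\in[0,1]$, be $F_t$-minimal immersions, continuous in $t$ in $C^1_{\mathrm{loc}}$. Assume that:
\begin{enumerate}
\item $X_t\circ\tau=X_t+T_t$, where $\langle T_t,e\rangle$ is a non-zero constant.
\item There is a compact set $K\subset M$ such that, for every $t$, any two distinct points with the same image under $X_t$ lie over $K$.
\item $X_0$ is injective.
\end{enumerate}
Then $X_t$ is injective for all $t$.
\end{proposition}

\begin{proof}
Let $I$ be the set of those $t$ for which $X_t$ is injective. Suppose that $t_n\to t$ and $X_{t_n}(p_n)=X_{t_n}(q_n)$ with $p_n\neq q_n$. By (1) and (2), after applying a power of $\tau$ to each pair, $p_n$ and $q_n$ stay in a compact set. So we may assume that $p_n\to p$ and $q_n\to q$. We have $p\neq q$, because the $X_{t_n}$ converge in $C^1$ to an immersion. Hence $t\notin I$, and $I$ is open. The same argument with $t_n=t$ shows that
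\[
D_t=\{p\in\widetilde M:\ X_t(p)=X_t(q)\text{ for some }q\neq p\}
\]
is closed.

Now let $t$ be a limit of points $t_n\in I$, and let $X_t(p)=X_t(q)$ with $p\neq q$. The sheets through $p$ and $q$ are tangent, since a transverse intersection would persist for $X_{t_n}$. Write both as graphs over a small disk of the common tangent plane. The corresponding sheets of $X_{t_n}$ are disjoint graphs, so they are ordered. Then the limit graphs touch without crossing, and they coincide by the maximum principle.

Thus $D_t$ is also open. By (2) it is not the whole of $\widetilde M$, so it is empty. This shows that $I$ is closed, and $I=[0,1]$ by (3).
\end{proof}

\section{Helicoids}

In this section we are in case (H). From \eqref{e:mu} and the H\"older continuity of $u_c$ we get, as $z\to0$,
\begin{align}
\eta_c&=\re\Big(c\,W(0)\frac{dz}{z^2}\Big)+O(|z|^{-5/4})|dz|,\label{e:H1}\\
\langle\eta_c,e\rangle&=-\re\Big(c\,\frac{dz}{z}\Big)+O(|z|^{-1/4})|dz|.\label{e:H2}
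\end{align}
Let $T(c)=\int_{|z|=1}\eta_c$. Shrinking the circle in \eqref{e:H2}, we find that $\langle T(c),e\rangle=2\pi\im c$.

\begin{lemma}\label{l:axis}
We have $\sigma^*\eta_c=\eta_{-\bar c}$ and $T(c)=\dfrac{2\pi\im c}{F(e)}\,DF(e)$.
\end{lemma}

\begin{proof}
We first compute the period of the closed form $DF(\Phi)\times\eta_c$. By \eqref{e:conf},
\[
DF(\Phi(z))=DF(e)+\lambda(0)\re(\bar z\,W(0))+O(|z|^2).
\]
Let $Z=\re W(0)\times\im W(0)$, which is a non-zero multiple of $e$. For $c_1,c_2\in\C$ we have $\re(c_1W(0))\times\re(c_2W(0))=\im(c_1\overline{c_2})Z$. Integrating over $|z|=r$, using \eqref{e:H1} and letting $r\to0$, we obtain
\begin{equation}\label{e:flux}
\int_{|z|=1}DF(\Phi)\times\eta_c=DF(e)\times T(c)-2\pi\lambda(0)(\re c)\,Z .
\end{equation}

By Lemma \ref{l:sigma}, $\sigma^*$ is a linear involution of $\mathcal V$, so $\mathcal V$ is the sum of its two eigenspaces. Note that $\sigma$ acts on the unit circle as the rotation by $\pi$.

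If $\sigma^*\eta_c=-\eta_c$, then $T(c)=0$, and so $c$ is real. If $\sigma^*\eta_c=\eta_c$, then $\sigma^*$ changes the sign of $DF(\Phi)\times\eta_c$, because $DF$ is odd. Hence \eqref{e:flux} vanishes. Taking the inner product with $DF(e)$ and using that $\langle DF(e),e\rangle>0$, we get $\re c=0$. It then follows that $DF(e)\times T(c)=0$.

Since $\dim\mathcal V=2$, the eigenspaces for $-1$ and $1$ are exactly $\{\eta_c:c\in\R\}$ and $\{\eta_c:c\in i\R\}$. Both formulas follow by linearity.
\end{proof}

Let $\widetilde M$ be the universal cover of $M$, with coordinate $\log z$. The lift $\tilde\sigma(\log z)=-\overline{\log z}+\pi i$ of $\sigma$ has as its square the generator $\tau(\log z)=\log z+2\pi i$. We denote by $X_c:\widetilde M\to\R^3$ the primitive of $\eta_c$ which vanishes at $\log z=0$.

If $\im c\neq0$, then $Y_c=\Pi_{T(c)}\circ X_c$ is well defined on $M$. By \eqref{e:H1}, Lemma \ref{l:end} applies to $Y_c$ near $z=0$, in the variable $w=1/z$.

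\begin{proof}[Proof of Theorem \ref{t:helicoid}]
Take $X=X_i$, $T=T(i)$ and $Y=Y_i$. By Lemma \ref{l:axis}, $T$ is parallel to $DF(e)$ and $X\circ\tilde\sigma-X$ is constant. As $\tilde\sigma^2=\tau$, we get
\begin{equation}\label{e:half}
X\circ\tilde\sigma=X+\tfrac12T,\qquad Y\circ\sigma=Y .
\end{equation}
Hence $|Y|\to\infty$ at both ends of $M$, and $X$ is proper.

We claim that $X$ is injective. Carry out the construction for each $F_t$, obtaining $X^t$, $T_t$ and $Y^t$, with $\langle T_t,e\rangle=2\pi$. By \eqref{e:classical}, $X^0$ is the standard embedding of the helicoid. It remains to check hypothesis (2) of Proposition \ref{p:embedded}.

By Lemma \ref{l:end} there is $\delta\in(0,1)$ such that every $Y^t$ is injective on $E=\{0<|z|<\delta\}$. Choose $R$ such that $|Y^t|\leq R$ on $M\setminus(E\cup\sigma E)$ for all $t$. The sets $\{|Y^t|\leq R\}$ are contained in a fixed compact set $K$. Suppose that $X^t(p)=X^t(q)$ and that $p$ does not lie over $K$. Then $p$ and $q$ both lie over $E\cup\sigma E$. By \eqref{e:half} and the injectivity of $Y^t$ on $E$, we have $p=\tilde\sigma^j(q)$ for some $j\in\Z$. Thus $X^t(p)=X^t(q)+\frac j2T_t$, which forces $j=0$ and $p=q$.

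Therefore $\mathcal H_e=X(\widetilde M)$ is properly embedded. Its quotient by $T$ is $M$, and the Gauss map $\Phi$ is a diffeomorphism from $M$ onto $\s^2\setminus\{\pm e\}$. This gives the total curvature and the transversality. Finally, points far from the line $\R T$ have $|Y|$ large, so they lie over points close to $0$ or $\infty$. There the normal is close to $\pm e$.
\end{proof}

\section{Riemann examples}

In this section we are in case (R). Rotate the coordinate $z$ so that $v=\Phi(\rho)$ with $\rho>0$. Then $-v=\Phi(-1/\rho)$. Let $\overline M=M\cup\{p_0,p_\infty\}$ be the closed torus, where $p_0$ and $p_\infty$ are the points over $0$ and $\infty$.

Choose a great circle $\Gamma$ of $\Ch$ which separates the segment $[0,\rho]$ from its image $[-\infty,-1/\rho]$ under $\sigma$. Each disk bounded by $\Gamma$ contains two branch values, so its preimage in $\overline M$ is an annulus. Hence $\Gamma$ lifts to two disjoint non-separating curves $\gamma$ and $\iota\gamma$.

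Let $\tilde\sigma$ be the lift of $\sigma$ with $\tilde\sigma(\gamma)=\gamma$. It preserves the orientation of $\gamma$, reverses the orientation of $\overline M$, and interchanges $p_0$ and $p_\infty$. Let $\kappa\in H^1(\overline M;\R)$ be the class given by the intersection number with $\gamma$. Then $\tilde\sigma^*\kappa=-\kappa$.

By \eqref{e:mu} we have
\begin{equation}\label{e:height}
\langle\eta_c,e\rangle=\re\Big(u_c\,\mu\,\frac{dz}{y}\Big).
\end{equation}
The form $dz/y$ is holomorphic and has no zeros on $\overline M$. So, for $c\neq0$, the form \eqref{e:height} extends to a continuous closed form without zeros on $\overline M$. The next proposition solves the period problem.

\begin{proposition}\label{p:period}
There is a unique $\eta\in\mathcal V$ such that $\langle\eta,e\rangle$ represents $\kappa$. It satisfies $\tilde\sigma^*\eta=-\eta$. Moreover, there is $T\in\R^3$ with $\langle T,e\rangle=1$ such that
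\[
\int_\ell\eta=\kappa(\ell)\,T\qquad\text{for every closed curve }\ell\subset M .
\]
\end{proposition}

\begin{proof}
A form without zeros on a closed surface is not exact. Thus the linear map $\mathcal V\to H^1(\overline M;\R)$ given by $\eta\mapsto[\langle\eta,e\rangle]$ is injective. Both spaces have dimension two, so it is an isomorphism, and this defines $\eta$. By Lemma \ref{l:sigma} the isomorphism commutes with $\tilde\sigma^*$. Hence $\tilde\sigma^*\eta=-\eta$, and
\[
\int_\gamma\eta=\int_\gamma\tilde\sigma^*\eta=-\int_\gamma\eta .
\]
So the period along $\gamma$ vanishes.

The involution $\iota$ preserves small oriented loops around $p_0$ and $p_\infty$, while $\iota^*\eta=-\eta$. Hence the periods along these loops also vanish. Together with $\gamma$ and a curve $\ell_0$ with $\kappa(\ell_0)=1$, these loops generate $H_1(M;\Z)$. We conclude by taking $T=\int_{\ell_0}\eta$.
\end{proof}

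The class $\kappa$ determines an infinite cyclic covering of $\overline M$ by an open annulus $\mathcal A$, with generator $\tau$. Let $\widetilde M\subset\mathcal A$ be the preimage of $M$. It is an annulus with an infinite discrete set removed, so it has genus zero. By Proposition \ref{p:period}, $\eta$ has a primitive $X:\widetilde M\to\R^3$, and $X\circ\tau=X+T$.

The height $h=\langle X,e\rangle$ extends to a $C^1$ function on $\mathcal A$ without critical points, and $h\circ\tau=h+1$. Hence $h$ is a fibration of $\mathcal A$ over $\R$, and each level set is a single circle. We translate $X$ so that $h$ is an integer at the lifts of $p_0$.

\begin{lemma}\label{l:ends}
The function $h$ takes values in $\Z$ over $0$ and $\rho$, and in $\frac12+\Z$ over $\infty$ and $-1/\rho$. A punctured neighbourhood of a lift $p$ of $p_0$ or $p_\infty$ is mapped by $X$ onto a graph asymptotic to $P_{h(p)}$. The map $Y=\Pi_T\circ X$ is well defined and proper on $M$, and it is injective near each puncture.
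\end{lemma}

\begin{proof}
Let $\ell$ be a lift of an arc joining $0$ to another branch value and transverse to $\Gamma$. Since $\iota^*\eta=-\eta$, we have
\[
2\int_\ell\langle\eta,e\rangle=\kappa(\ell-\iota\ell).
\]
This integer has the same parity as the number of times that the arc crosses $\Gamma$. The first assertion follows.

Near $p_0$, use the coordinate $\zeta$ with $z=\zeta^2$, and put $w=1/\zeta$. Then $\varphi\,dz$ is a non-zero constant times $(1+O(|\zeta|^2))\,dw$, and $u_cW=cW(0)+O(|\zeta|^{3/2})$. Therefore
\[
\eta=\re\big(c'W(0)\,dw\big)+O(|w|^{-3/2})|dw|\qquad\text{with }c'\neq0 .
\]
So Lemma \ref{l:end} applies to $Y$, and also to the orthogonal projection of $X$ onto $e^\perp$. As $h$ is continuous at $p$, the end is a graph asymptotic to $P_{h(p)}$. The statements at $p_\infty$ follow from $\tilde\sigma^*\eta=-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:riemann}]
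By Lemma \ref{l:ends}, $X$ is proper. To prove that it is injective, carry out the construction for each $F_t$, with $\rho$ and $\gamma$ fixed. The isomorphism in the proof of Proposition \ref{p:period} is continuous in $t$. Hence so are the resulting $X^t$, $T_t$ and $Y^t$.

Choose punctured neighbourhoods $E_0$ of $p_0$ and $E_\infty$ of $p_\infty$ such that, for all $t$, the map $Y^t$ is injective on each of them and the height on each lift differs from its limit by less than $\frac14$. Choose $R$ such that $|Y^t|\leq R$ outside $E_0\cup E_\infty$ for all $t$. The sets $\{|Y^t|\leq R\}$ are contained in a fixed compact set $K$.

Suppose that $X^t(p)=X^t(q)$ and that $p$ does not lie over $K$. Then $p$ and $q$ belong to lifts of $E_0$ or $E_\infty$. The limit heights of two different lifts differ by at least $\frac12$, so $p$ and $q$ belong to the same lift. Then $p=q$ by the injectivity of $Y^t$. This is hypothesis (2) of Proposition \ref{p:embedded}.

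For $t=0$ we have a classical Riemann example, see \cite{LRW,MPR}. Let us check its embeddedness directly. Now $\mu=-1$ and $u_c=c$. The curve $\gamma$ is homologous, up to sign, to the preimage of $[0,\rho]$, on which $y$ is imaginary. Hence $c$ is real and $dh=-c\re(dz/y)$.

The preimages of $[0,\rho]$ and $[-\infty,-1/\rho]$ are thus the level curves through the ends. Along each of them the horizontal part of the normal is parallel to a fixed line. So $X^0$ maps each of them, with the puncture removed, injectively onto a straight line.

Any other level curve projects injectively onto a curve which separates these two segments, so it winds once around $z=0$. Parametrize it so that $dz/y=i\,ds$. Then $d\arg z=\re(y/z)\,ds$. Since
\[
(y/z)^2=z-1/z+1/\rho-\rho,
\]
the quotient $y/z$ is imaginary only over the two segments. Hence $\arg z$ is strictly monotone, and the image of the level curve is a locally convex plane curve with rotation index $\pm1$. Such a curve is embedded. As each height corresponds to a single level curve, $X^0$ is injective.

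By Proposition \ref{p:embedded}, $\mathcal R_{e,v}=X(\widetilde M)$ is properly embedded. The Gauss map of the quotient has degree two, which gives item (1). Item (2) follows from Lemma \ref{l:ends} and the description of the level sets of $h$. Finally, the Gauss curvature vanishes exactly at the branch points of the Gauss map, which lie over $\rho$ and $-1/\rho$. By Lemma \ref{l:ends}, the points with normal $v$ are at the heights of the ends with limit normal $e$, and those with normal $-v$ are at the heights of the ends with limit normal $-e$. This proves item (3).
\end{proof}

\section{Uniqueness of the periodic helicoid}

The analysis of the ends below follows the classical one \cite{O,T,MR1}, with the similarity principle in place of holomorphicity. We will use two published results:
\begin{itemize}
\item A complete orientable surface with finite total curvature is conformally a closed Riemann surface with finitely many punctures \cite{H}.
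\item If $f_0$ is holomorphic and has no zeros on a punctured disk, and $\int|f_0||d\zeta|=\infty$ along every path tending to the puncture, then $f_0$ has a pole there \cite[Lemma 9.6]{O}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Doubling the translation if necessary, we may assume that it preserves the orientation of $\Sigma$. The quotient $M'$ is then an open annulus with universal cover $\Sigma$. Let $X$ be the inclusion of $\Sigma$. Proposition \ref{p:rep} gives a complex structure on $M'$, a meromorphic function $g$ and a form $\omega$ with $dX=\re(W(g)\,\omega)$.

This complex structure is uniformly quasiconformal to that of the induced metric. Hence both ends are punctures, and $M'=\C\setminus\{0\}$. The map $g$ is not constant, and its image has finite area counted with multiplicity. By Picard's theorem it extends to a rational map of some degree $d\geq1$.

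Consider one of the punctures, with limit normal $e'$. Use on $\s^2$ the coordinate of Section 2 associated with $e'$, and choose a coordinate $\zeta$ centered at the puncture such that $g=\zeta^k$. Here $1\leq k\leq d$. Write $\omega=f\,d\zeta$. The function $f$ has no zeros, and $|f_{\bar\zeta}|\leq C|f|$ by \eqref{e:omega}. Solving $s_{\bar\zeta}=f_{\bar\zeta}/f$, we can write $f=f_0\exp(s)$, where $s$ is of class $C^{0,3/4}$ across the puncture and $f_0$ is holomorphic without zeros. Since $M'$ is complete, $f_0$ has a pole. Thus
\[
\omega=\big(c+O(|\zeta|^{3/4})\big)\zeta^{-n-1}d\zeta,\qquad c\neq0,\quad n\geq0 .
\]
The bundle $K_{\Ch}\otimes g^*K_{\Ch}$ has degree $-2-2d$, and $\omega$ has no zeros. Therefore the two values of $n$ satisfy
\begin{equation}\label{e:degree}
n_0+n_\infty=2d .
\end{equation}

\begin{claim}
At each puncture, $n\leq k$.
\end{claim}

Suppose that $n>k$. Let $X'$ be the component of $X$ orthogonal to $e'$, and let $h=\langle X,e'\rangle$. By \eqref{e:mu}, as $\epsilon\to0$ we have
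\[
\big(\epsilon^nX'(\epsilon\zeta),\ \epsilon^{n-k}h(\epsilon\zeta)\big)\longrightarrow
\Big(-\frac{\re(c\,W(0)\zeta^{-n})}{n},\ \frac{\re(c\,\zeta^{k-n})}{n-k}\Big)
\]
in $C^1_{\mathrm{loc}}$ on the universal cover of $\C\setminus\{0\}$. The maps on the left are injective, because $\Sigma$ is embedded.

In the limit, the points $\zeta$ and $\exp(2\pi i/n)\zeta$ have the same first component, and this component is a local diffeomorphism. Their heights differ by $\re(c''\zeta^{k-n})$, where $c''\neq0$ because $0<k<n$. This function has zeros, and its gradient does not vanish. So the limit has a transverse self-intersection, which persists for small $\epsilon$. This contradiction proves the claim.

The claim and \eqref{e:degree} give $n=k=d$ at both punctures. Thus each puncture is the only preimage of its image under $g$. In particular, the two limit normals are different. At each end, $\epsilon^dX(\epsilon\zeta)$ converges in $C^1_{\mathrm{loc}}$ to a covering of the limit tangent plane minus the origin. If the two limit planes were different, they would meet transversally, and so would the two ends. Hence the limit normals are $e$ and $-e$ for some $e\in\s^2$. With the coordinate of Section 2 associated with $e$, we may assume that $g=\zeta^d$ on the whole of $M'$.

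Write $\omega=u\,g^*(z^{-2}dz)$. Since $n=d$ at both punctures, $u$ is bounded. It solves the pull-back of \eqref{e:u} by $g$, whose coefficients satisfy the hypothesis of Lemma \ref{l:liouville}. The functions $u_c\circ g$ solve the same equation, so $u=u_c\circ g$ for some $c\neq0$. This means that, up to a translation, $\Sigma$ is parametrized injectively by the map $X_c$ of Section 4. The given translation is a multiple of $T=T(c)$, so $\im c\neq0$ by Lemma \ref{l:axis}.

\begin{claim}
$\re c=0$.
\end{claim}

By Lemma \ref{l:axis}, $X_c\circ\tilde\sigma-X_{-\bar c}$ is constant and $T(-\bar c)=T$. So Lemma \ref{l:end} applies near $z=0$ to both $Y_c$ and $Y_c\circ\sigma$. Fix a unit vector $\nu\in e^\perp$. For large $r$ there are continuous paths $z_1(r)$ and $z_2(r)$ tending to $0$ such that
\[
Y_c(z_1(r))=Y_c(\sigma z_2(r))=r\nu ,
\]
and $rz_1(r)$ and $rz_2(r)$ have non-zero limits. Let $p(r)$ and $q(r)$ be continuous lifts of $z_1(r)$ and $\sigma z_2(r)$ to $\widetilde M$. Applying \eqref{e:H2} with $c$ and with $-\bar c$, we get
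\[
\langle X_c(p(r))-X_c(q(r)),e\rangle=2(\re c)\log r+O(1).
\]
The vector $X_c(p(r))-X_c(q(r))$ is parallel to $T$. If $\re c\neq0$, it equals $jT$ for some $j\in\Z$ and some arbitrarily large $r$. Then $X_c(p(r))=X_c(\tau^jq(r))$, although these two points lie over different ends of $M$. This contradicts the injectivity of $X_c$, and proves the claim.

Therefore $c=it$ with $t\in\R\setminus\{0\}$, and $\Sigma$ is a translate of $t\,\mathcal H_e$.
\end{proof}

\begin{remark}
The evenness of $F$ has been used in two essential ways. It produces the involution of Lemma \ref{l:sigma}, which closes the periods. It also gives the maximum principle between sheets with opposite normals in Proposition \ref{p:embedded}. Our arguments do not cover integrands that are not even.
\end{remark}

\end{document}
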